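# An Algorithm for Generalized Sorting with $O(n\log^2 n)$ Comparisons

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the generalized sorting problem, $n$ items are to be sorted, but only the pairs forming the $m$ edges of a given graph may be compared. The graph is promised to determine the order. The best previous bound on the number of comparisons is $\tilde O(\sqrt{mn})$ [Kuszmaul and Narayanan, 2021], which is $\tilde O(n^{3/2})$ for dense graphs, while the lower bound is $\Omega(n\log n)$. We present a randomized polynomial-time algorithm that makes $O(n\log n\log(2+m/n))=O(n\log^2 n)$ expected comparisons on every graph. This determines the complexity of the problem up to one logarithmic factor. We also study the problem without the promise, and show that $\tilde O(n+n^2/w)$ comparisons suffice to find the directions of all but $w$ edges. This is optimal up to polylogarithmic factors for $w\le n$.

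## 1 Introduction

Let $G=(V,E)$ be a known simple graph with $n$ vertices and $m$ edges, and let $\prec$ be an unknown linear order on $V$. A *probe* of an edge $uv$ tells us whether $u\prec v$. Pairs that are not edges cannot be compared. We are promised that any two consecutive vertices of $\prec$ are adjacent, which is exactly the condition under which the edges determine the order. The *generalized sorting problem* is to find $\prec$ with few probes.

The problem is the case of sorting with priced comparisons [5] in which every price is $1$ or $\infty$. Huang, Kannan, and Khanna [11] gave the first subquadratic algorithm for arbitrary graphs, with $\tilde O(n^{3/2})$ probes. Kuszmaul and Narayanan [15] obtained $\tilde O(\sqrt{mn})$, which to our knowledge is the best previous bound. Both algorithms are randomized. The complete graph gives a lower bound of $\Omega(n\log n)$, and it has been open whether $\tilde O(n)$ probes suffice for all graphs.

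We answer this question affirmatively. Our algorithm always returns the correct order, runs in expected polynomial time, and makes
$$O\big(n\log n\,\log(2+m/n)\big)=O(n\log^2 n)$$
probes in expectation. We do not remove the remaining logarithmic factor, and we do not obtain a deterministic bound.

Our starting point is the principle behind the *$\Gamma$-algorithm framework* of Chan and Zheng [4], which goes back to Fredman [7] and which Wang [18] used to compute closest points for segments. When many comparisons depend on few parameters, they have few possible patterns of outcomes. One can then guess the outcomes and pay only for the logarithm $\Phi$ of the number of patterns.

Applied to the $n!$ orders of $V$, this principle gives only the known bound $\tilde O(\sqrt{mn})$. As in [18], the main work is to find a structure to which the principle applies more profitably. We show that, among $h$ edges whose directions have been guessed, the wrong guesses can be confined to half of the edges by a structure with $\Phi=\tilde O(n^2/h)$. This potential *decreases* as the graph becomes denser, which offsets the higher cost of finding wrong guesses in a dense graph.

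The structure is a list of pivots whose neighborhoods are removed one after another, an idea that resembles the graph containers of Kleitman and Winston [13]. We analyze it with a sampling argument in the style of Clarkson and Shor [6], and amplify it by boosting [8]. The last few wrong guesses are repaired by an algorithm of Lu, Ren, Sun, and Zhang [16].

Only this repair uses the promise. We therefore also obtain a result for the *approximate orientation problem*, in which $G$ and $\prec$ are arbitrary and the goal is to direct all but $w$ edges correctly. We solve it with $\tilde O(n+n^2/w)$ probes and prove a lower bound of $\Omega(n^2/w)$ for $w\le n$.

**Other related work.** Near-linear bounds were known for special graphs. If $G$ is the path of $\prec$ together with independent random edges of probability $p$, then $O(n\log(np))$ probes suffice [15]. The related nuts-and-bolts problem [1] can be solved deterministically with $O(n\log n)$ comparisons [14]. Banerjee and Richards [2] studied graphs with few missing edges, and Jiang et al. [12] extended generalized sorting to partial orders. The local sorting problem [9] also asks for the directions of the edges of a graph, but it allows every pair to be compared.

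**Outline.** Section 2 introduces notation and three counting tools. Section 3 presents the sorting algorithm. Section 4 treats the approximate orientation problem.

## 2 Preliminaries

The order $\prec$ is fixed before the algorithm starts. We assume $n\ge2$, write $\log$ for the logarithm to base 2, and put $\lambda=\log(2+m/n)$.

A *guess* assigns directions to some edges. An edge $e$ guessed as $u\to v$ has *tail* $t(e)=u$ and *head* $v$. It is *correct* if $u\prec v$ and *wrong* otherwise. A linear order on $V$ is *consistent* if it agrees with all probes made so far. A consistent order can be found by topological sorting, without further probes.

**Counting outcomes.** The first tool converts a bound on the number of patterns into a bound on the number of undetected errors. It is known in learning theory as Occam's razor [3].

**Lemma 1.** *Let $H$ be a set of $h$ edges, let $\mathcal F$ be a fixed family of subsets of $H$, and let $\Phi=\ln|\mathcal F|$. Draw $q$ edges of $H$ independently and uniformly. With probability at least $1-n^{-4}$, every $F\in\mathcal F$ that contains no drawn edge satisfies $|F|<(\Phi+4\ln n)\,h/q$.*

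*Proof.* A set $F$ is missed with probability at most $e^{-q|F|/h}$. Take a union bound over the members of $\mathcal F$ of size at least $(\Phi+4\ln n)h/q$. ∎

The second tool is a bound attributed to Fredman; see [10].

**Lemma 2.** *Fix at most $M$ nonempty subsets of a $K$-element set. As the linear order on the $K$ elements varies, the vector of minima of these subsets takes at most $\binom{M+K}{K}$ values.*

*Proof.* Let $(a_i)$ and $(a_i')$ be the vectors of minima under two orders, and suppose that each element occurs equally often in both. Let $r$ be the rank function of the first order. Then $r(a_i)\le r(a_i')$ for every $i$, while $\sum_i r(a_i)=\sum_i r(a_i')$. Hence the two vectors are equal. A vector of minima is thus determined by $K$ nonnegative multiplicities with sum at most $M$. ∎

The third tool is the standard combination of symmetrization and Massart's lemma [17, Chapter 3].

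**Lemma 3.** *Let $\mathcal G$ be a class of $\{0,1\}$-valued functions on a finite set. Suppose that, on any $M$ points, the functions of $\mathcal G$ produce at most $\Pi$ distinct vectors of values. If $z,z_1,\dots,z_M$ are independent and identically distributed, then*
$$\mathbb E\,\max_{g\in\mathcal G}\Big(\mathbb E\,g(z)-\frac1M\sum_{i=1}^M g(z_i)\Big)\le 2\sqrt{\frac{2\ln\Pi}{M}}.$$

## 3 The generalized sorting problem

Our algorithm first computes a guess for all edges and then repairs it. We begin with the repair, since it tells us how good the guess has to be.

### 3.1 A review of the algorithm of Lu, Ren, Sun, and Zhang [16]

The following result is from [16]. We include a proof for completeness.

**Lemma 4.** *Suppose that consecutive vertices of $\prec$ are adjacent. Given a guess for all edges, of which $w$ are wrong, we can find $\prec$ with $O(n\log n+w)$ expected probes. The value of $w$ need not be known.*

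*Proof.* For each vertex $v$, let $I(v)$ initially be the set of tails of the edges guessed into $v$. When this procedure finds $u\to v$ to be wrong, it deletes $u$ from $I(v)$. Let $J(v)\subseteq I(v)$ be the fixed, unknown set of tails of the correct edges into $v$.

We grow a set $S$, initially empty, and maintain that the true direction of every edge guessed into a vertex of $S$ is known. In particular, the true directions in $G[S]$ are known. A pair $(u,u')$, possibly with $u=u'$, is *closed* if both vertices are in $S$ and one reaches the other along true directions in $G[S]$. Otherwise it is *open*. As $S$ grows, closed pairs stay closed.

A vertex $v\notin S$ is *ready* if $J(v)^2$ contains no open pair. The smallest vertex outside $S$ is ready, because by the promise all smaller vertices lie on one directed path in $G[S]$.

Each iteration adds one vertex to $S$. A vertex $v\notin S$ may hold a *witness*, which is an open pair known to lie in $J(v)^2$. We first discard the witnesses that have become closed. Then, for every $v\notin S$ without a witness, we repeat the following trial until $v$ has a witness or $I(v)^2$ has no open pair:

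> Choose a uniformly random open pair in $I(v)^2$ and probe the edges from its vertices to $v$. If they are correct, the pair becomes the witness. Otherwise, delete the tails of the wrong edges from $I(v)$.

The vertices outside $S$ that now have no witness are exactly the ready ones. Let $v$ be the ready vertex of least index. Since $I(v)^2$ has no open pair, the order of $I(v)$ is known. We probe the edges from $I(v)$ to $v$, starting with the largest tail, until one is correct or none remains. The remaining edges are correct by transitivity, and we add $v$ to $S$. When $S=V$, all directions are known, and hence so is $\prec$.

Apart from one probe per added vertex, every probe can be charged to a deleted wrong edge or to a new witness, with at most two probes charged to each. It remains to count the witnesses.

The sequence of sets $S$ does not depend on the random choices, so each pair closes at a predetermined time. A new witness of $v$ is uniformly distributed among the open pairs of $J(v)^2$. With probability at least $1/2$, at most half of these pairs are still open when the witness closes. Since $|J(v)^2|\le n^2$, the expected number of witnesses of $v$ is $O(\log n)$. ∎

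### 3.2 Our new algorithm

By Lemma 4, it suffices to compute a guess with $\tilde O(n)$ wrong edges. Suppose we probe $q$ random edges and direct all edges by a consistent order. Lemma 1, with $\Phi\le n\ln n$, shows that $\tilde O(mn/q)$ edges are wrong. Balancing this against $q$ gives $\tilde O(\sqrt{mn})$ probes in total.

To do better, we work in rounds. Each round commits to the directions of at least half of the remaining edges. Our goal is the following lemma, in which the number of errors does not depend on $h$.

**Lemma 5.** *Let $H\subseteq E$ have $h\ge 8n$ edges, and let $q\ge n\log n$ be an integer. With $O(q)$ probes we can compute a set $H'\subseteq H$ and a guess for $H\setminus H'$ such that, with probability at least $1-4n^{-4}$,*

1. *$|H'|\le h/2$, and*
2. *the guess has $O(n^2\log^2 n/q)$ wrong edges.*

We use the parameters
$$\epsilon=\frac1{100},\qquad D=\Big\lfloor\frac h{8n}\Big\rfloor,\qquad K=\Big\lceil\frac n{\epsilon D}\Big\rceil,\qquad T=\lceil100\log n\rceil .$$
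Since $h/(16n)\le D\le n$, we have
$$KD=O(n)\qquad\text{and}\qquad Kh=O(n^2).\tag{1}$$

A round has four steps.

1. Compute a rough guess for $H$.
2. Group most of the edges into *bundles*, each consisting of $D$ edges with a common head, of which few are wrong. Let $H_1$ be the union of the bundles.
3. Probe $q$ independent uniformly random edges of $H$. Let $Y$ be the set of those that lie in $H_1$ and are wrong.
4. Compute a *container* $A$ with $Y\subseteq A\subseteq H_1$ and $|A|\le h/4$. Commit to the rough guess on $H_1\setminus A$, and put all other edges of $H$ in $H'$.

The container will come from a family of only $2^{O(K\log^2 n)}$ sets. Lemma 1 will then show that it contains nearly all wrong edges of $H_1$, and not just those in $Y$.

**Remark.** The reason such containers exist is as follows. Imagine scanning some pivot vertices in increasing order, and let each pivot *cover* its smaller neighbors. If $u\to v$ is wrong, then $v\prec u$, so $u$ is still uncovered when the scan passes $v$. In contrast, if $v$ is distributed like the pivots, then most of its smaller neighbors are already covered at that moment, because a vertex can be covered for the first time only once. The wrong edges into $v$ are therefore among those whose tails are covered last. We do not know the true order of the pivots, but we will see that a consistent order works as well.

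The next three subsections give the details.

### 3.3 Forming the bundles

**The first step.** We probe $\lceil(16/\epsilon)(n+4)\ln n\rceil$ independent uniformly random edges of $H$ and direct all of $H$ by a consistent order. This is the rough guess. For the rest of the round, tails, heads, and wrong edges refer to it. Let $X$ be its set of wrong edges.

Apply Lemma 1 to the family that contains, for each linear order of $V$, the set of edges of $H$ on which that order disagrees with $\prec$. Here $\Phi\le n\ln n$, and $X$ is a member that contains no drawn edge. Hence, with probability at least $1-n^{-4}$,
$$|X|\le\epsilon h/16.\tag{2}$$

**The second step.** For each vertex, we split the edges guessed into it into groups of exactly $D$ edges, leaving fewer than $D$ edges over. There are at most $h/D\le16n$ groups, and at most $nD\le h/8$ edges are left over.

In each group we probe $c_1\lceil\log n\rceil$ independent uniformly random edges, where $c_1$ is a constant. We drop the group if more than a $3\epsilon/4$ fraction of these probes find a wrong edge. The groups that remain are the bundles.

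For $c_1$ large enough, Hoeffding's inequality and a union bound show that, with probability at least $1-n^{-4}$, every sampled fraction is within $\epsilon/4$ of the true fraction. In this case,
$$\text{every bundle has at most }\epsilon D\text{ wrong edges,}\tag{3}$$
and every dropped group has at least $\epsilon D/2$ wrong edges. By (2), the dropped groups then contain at most $2|X|/\epsilon\le h/8$ edges. Therefore
$$|H\setminus H_1|\le h/4.\tag{4}$$

The two steps use $O(n\log n)$ probes.

### 3.4 Computing one pivot list

We say that a bundle $b$ *covers* a vertex $x$ if $x$ is the tail of a correct edge of $b$. With $D$ probes we can learn which vertices $b$ covers.

A *pivot list* is a sequence $\tau$ of $K$ bundles, with repetitions allowed. For a vertex $x$, let $f_\tau(x)$ be the first position in $\tau$ whose bundle covers $x$, or $K+1$ if there is none. The *score* of an edge $e$ in a bundle $b$ is
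$$s_\tau(e)=\frac1D\,\Big|\big\{e'\in b:\ f_\tau(t(e'))\ge f_\tau(t(e))\big\}\Big|\ \in(0,1].$$
Thus an edge has a small score if its tail is covered late compared with the other tails of its bundle. Once the bundles of $\tau$ have been probed, the scores of all edges of $H_1$ can be computed without further probes.

**Observation 6.** *For every pivot list, the scores of any $a$ edges of one bundle sum to at least $a^2/(2D)$.*

*Proof.* Arrange the $a$ edges by nonincreasing value of $f_\tau$ at their tails. The $i$-th edge has score at least $i/D$. ∎

The next lemma is the core of the algorithm. It finds a list under which the known wrong edges have small scores on average.

**Lemma 7.** *Assume (3), and let $\mu$ be any given probability distribution on $Y$. With $O(n)$ probes we can compute a random pivot list $\tau$, all of whose bundles are fully probed, such that*
$$\mathbb E\Big[\sum_{e\in Y}\mu(e)\,s_\tau(e)\Big]\le3\epsilon .$$

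*Proof.* Let $M=c_2K$, where the integer constant $c_2$ is fixed below, and let $N=K+M$. The algorithm is as follows.

1. Draw $e_1,\dots,e_N$ independently from $\mu$. Let $b_i$ be the bundle of $e_i$ and let $v_i$ be its head. Probe all edges of $b_1,\dots,b_N$.
2. Compute a consistent order of $V$. Sort the indices $1,\dots,N$ by the positions of their heads in this order, breaking ties by index.
3. Choose a uniformly random set $P$ of $K$ indices, independently of everything else. Let $\tau$ list the bundles $b_j$, $j\in P$, in the sorted order.

This takes $ND=O(n)$ probes by (1). Below, "before" and "after" refer to the sorted order of the indices. We first bound the scores of the drawn edges outside $P$, and then pass from these edges to $\mu$.

*The drawn edges.* Fix the drawn edges and the sorted order, so that only $P$ is random. Consider an index $i\notin P$, and let $u=t(e_i)$. Since $e_i\in Y$, a probe has shown that $v_i\prec u$. If $b_j$ covers $u$, then a probe has also shown that $u\prec v_j$. The consistent order respects both probes, so $j$ comes after $i$.

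It follows that if a vertex $x$ is covered by some $b_j$ with $j\in P$ before $i$, then $f_\tau(x)<f_\tau(u)$. Let $R_i$ be the number of vertices that are covered by $b_i$ but by no $b_j$ with $j\in P$ before $i$. An edge of $b_i$ that is counted in $s_\tau(e_i)$ is either wrong or has one of these $R_i$ vertices as its tail. The tails of a bundle are distinct, so (3) gives
$$s_\tau(e_i)\le\epsilon+R_i/D.\tag{5}$$

Now fix a vertex $x$ and list, in sorted order, the indices whose bundles cover $x$. The vertex $x$ contributes to $\sum_{i\notin P}R_i$ once for each index of this list that precedes the first member of $P$ in the list (or once for every index, if the list has no such member). Appending all remaining indices to the list cannot decrease this count. In a fixed list of all $N$ indices, the expected number of indices preceding the first member of $P$ is $M/(K+1)$. Summing over $x$, we obtain
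$$\mathbb E\sum_{i\notin P}R_i\le\frac{nM}{K+1}\le\epsilon DM .$$
Together with (5), this yields
$$\mathbb E\Big[\frac1M\sum_{i\notin P}s_\tau(e_i)\Big]\le2\epsilon.\tag{6}$$

*Passing to $\mu$.* For the analysis only, choose an independent uniformly random edge $e_i'\in b_i$ for each $i$. Condition on $P$ and on the edges $e_j$ with $j\in P$. Since $P$ is independent of the drawn edges, the $M$ pairs $(e_i,e_i')$ with $i\notin P$ are independent and identically distributed.

Each ordering $\rho$ of $P$ defines a pivot list, which we also denote by $\rho$. For two edges $e,e'$ of the same bundle, put $g_\rho(e,e')=1$ if $f_\rho(t(e'))\ge f_\rho(t(e))$, and $g_\rho(e,e')=0$ otherwise. The mean of $g_\rho(e,e')$ over a uniform $e'$ is $s_\rho(e)$. So the mean of $g_\rho$ under the distribution of our pairs is $\sum_e\mu(e)s_\rho(e)$.

Let $C(x)=\{j\in P: b_j\text{ covers }x\}$. We have $g_\rho(e,e')=0$ exactly when the set $C(t(e))\cup C(t(e'))$ is nonempty and its first element under $\rho$ lies outside $C(t(e))$. Thus $g_\rho(e,e')$ is determined by the minimum of one set that does not depend on $\rho$. By Lemma 2, on any $M$ pairs the functions $g_\rho$ produce at most
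$$\binom{M+K}{K}\le\exp\big(K(1+\ln(c_2+1))\big)$$
vectors of values.

Choose $c_2$ so large that $2\sqrt{2(1+\ln(c_2+1))/c_2}\le\epsilon$. Lemma 3 bounds the maximum over all orderings, so it applies to $\tau$ even though $\tau$ depends on all the drawn edges. Removing the conditioning, we get
$$\mathbb E\Big[\sum_e\mu(e)s_\tau(e)\Big]\le\mathbb E\Big[\frac1M\sum_{i\notin P}g_\tau(e_i,e_i')\Big]+\epsilon .$$
The algorithm does not use the edges $e_i'$. Averaging over them therefore turns the expectation on the right into the left side of (6). The lemma follows. ∎

### 3.5 Computing the container

For pivot lists $\tau_1,\dots,\tau_T$, define
$$A(\tau_1,\dots,\tau_T)=\Big\{e\in H_1:\ \sum_{k=1}^Ts_{\tau_k}(e)\le T/8\Big\}.$$
Suppose this set contains $a$ edges of some bundle. Observation 6 gives $Ta^2/(2D)\le aT/8$, that is, $a\le D/4$. Hence, for every choice of the lists,
$$|A(\tau_1,\dots,\tau_T)|\le h/4.\tag{7}$$

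If $Y$ is empty, we take $A=\emptyset$. Otherwise we use the following lemma.

**Lemma 8.** *Assume (3). With $O(n\log n)$ probes we can compute a set $A=A(\tau_1,\dots,\tau_T)$ that contains $Y$ with probability at least $1-n^{-4}$.*

*Proof.* Give every edge of $Y$ weight $1$. For $k=1,\dots,T$, apply Lemma 7 with $\mu$ proportional to the current weights to obtain $\tau_k$. Then multiply the weight of each $e\in Y$ by $1+s_{\tau_k}(e)$. This uses $O(nT)$ probes, after which $A$ is known.

Let $W_k$ be the total weight after $k$ iterations. By Lemma 7, the expectation of $W_k$ given the earlier iterations is at most $(1+3\epsilon)W_{k-1}$. Since $W_0\le n^2$, Markov's inequality shows that
$$W_T\le n^6(1+3\epsilon)^T$$
with probability at least $1-n^{-4}$.

For $s\in[0,1]$ we have $2^s\le1+s$. In the above event, every $e\in Y$ therefore satisfies
$$\sum_{k=1}^Ts_{\tau_k}(e)\le\log W_T\le6\log n+T\log1.03\le0.06\,T+0.043\,T<T/8 .$$
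Thus $Y\subseteq A$. ∎

### 3.6 Putting everything together

*Proof of Lemma 5.* The third step uses $q$ probes and the other steps use $O(n\log n)$, so the total is $O(q)$. With probability at least $1-3n^{-4}$, statements (2)–(4) hold and $Y\subseteq A$. In that case, (4) and (7) give
$$|H'|=|H\setminus H_1|+|A|\le h/2 .$$

The wrong edges to which we commit form the set $F^*=(X\cap H_1)\setminus A$. Condition on the first two steps. Let $\mathcal F$ consist of $X\cap H_1$ and of the sets
$$(X\cap H_1)\setminus A(\tau_1,\dots,\tau_T)$$
for all choices of $T$ pivot lists.

The algorithm does not know this family. However, the family is determined by $\prec$, the rough guess, and the bundles, so it is fixed before the sample of the third step is drawn. There are at most $16n$ bundles, and therefore
$$\Phi=\ln|\mathcal F|\le1+KT\ln(16n)=O(K\log^2 n).$$

The set $F^*$ belongs to $\mathcal F$. If $Y\subseteq A$, it contains no edge drawn in the third step. By Lemma 1 and (1), except with an additional probability of $n^{-4}$,
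$$|F^*|=O\Big(\frac{Kh\log^2 n}{q}\Big)=O\Big(\frac{n^2\log^2 n}{q}\Big).\qquad∎$$

Repeating the round gives a guess for the whole graph. Note that the promise has not been used.

**Lemma 9.** *For any graph, any order $\prec$, and any integer $q\ge n\log n$, we can compute a guess for all edges with $O(q\lambda)$ probes. With probability at least $1-4n^{-3}$, it has $O(n^2\lambda\log^2 n/q)$ wrong edges.*

*Proof.* Start with $H=E$. While $|H|\ge8n$, apply Lemma 5 and replace $H$ by $H'$. When fewer than $8n$ edges remain, probe them all. If some round fails to halve $|H|$, stop and guess the remaining edges arbitrarily.

There are at most $\lambda\le n$ rounds. The claim follows by summing the bounds of Lemma 5 over these rounds. ∎

Take $q=\lceil n\log n\rceil$. Lemma 9 makes $O(n\lambda\log n)$ probes. Its failure event adds at most $4m/n^3=O(1)$ to the expected number of wrong edges, so that expectation is also $O(n\lambda\log n)$. Lemma 4 then finds $\prec$ with $O(n\lambda\log n)$ further expected probes, and its output is correct whatever the guess is.

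All the computation consists of sampling, topological sorting, reachability tests, and arithmetic on rational weights of polynomial length. The families used with Lemmas 1–3 occur only in the analysis. We have proved our main result.

**Theorem 10.** *The generalized sorting problem on any graph with $n$ vertices and $m$ edges can be solved by a Las Vegas algorithm that runs in expected polynomial time and makes $O(n\log n\log(2+m/n))$ probes in expectation.*

**Corollary 11.** *The worst-case expected number of probes needed for generalized sorting on $n$ vertices is $\Omega(n\log n)$ and $O(n\log^2 n)$.*

*Proof.* The lower bound is the usual one for sorting, which is the case of the complete graph. The upper bound follows from Theorem 10 and $m\le n^2$. ∎

## 4 The approximate orientation problem

In this section, consecutive vertices of $\prec$ need not be adjacent. Finding all directions may now require $\Omega(n^2)$ probes, so we allow $w\ge1$ wrong edges.

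Apply Lemma 9 with $q=\lceil n\log n+Cn^2\lambda\log^2 n/w\rceil$, for a sufficiently large constant $C$. If $q>m$, we simply probe every edge instead. This gives the following trade-off.

**Theorem 12.** *For any graph on $n$ vertices, any order $\prec$, and any $w\ge1$, we can compute a guess for all edges using $O(n\log^2 n+(n^2/w)\log^4 n)$ probes and expected polynomial time. With probability at least $1-4n^{-3}$, at most $w$ edges are wrong.*

For $w\le n$, the next theorem shows that only the logarithmic factors can be improved.

**Theorem 13.** *For sufficiently large $n$ and $1\le w\le n$, there is a graph on $n$ vertices with the following property. Any randomized algorithm that, for every order, outputs a guess with at most $w$ wrong edges with probability at least $1/2$ must make $\Omega(n^2/w)$ probes in the worst case.*

*Proof.* Let $s=\lfloor\sqrt w\rfloor+1$ and $g=\lfloor n/(2s)\rfloor$. Take a complete bipartite graph whose sides $L$ and $R$ each consist of $g$ groups of $s$ vertices, and leave any other vertices isolated. Choose a group $L'$ of $L$ and a group $R'$ of $R$ uniformly at random, and order the vertices so that
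$$L\setminus L'\ \prec\ R'\ \prec\ L'\ \prec\ R\setminus R' .$$
The only edges directed from $R$ to $L$ are the $s^2$ edges between $R'$ and $L'$.

Consider a deterministic algorithm that makes at most $p$ probes, and run it with every probe answered in the direction from $L$ to $R$. This run touches at most $p$ pairs of groups. For every other choice of $(L',R')$, the algorithm follows the same run and gives the same output. Two different choices disagree on $2s^2>2w$ edges, so this output has at most $w$ wrong edges for at most one of them.

The success probability is therefore at most $(p+1)/g^2$. By averaging over the random bits, the same bound holds for randomized algorithms. Hence $p\ge g^2/2-1=\Omega(n^2/w)$. ∎
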